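\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{rk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\title[Granular Navier--Stokes equations]{Global regular solutions and inelastic collapse for the 1-D granular Navier--Stokes equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies the one-dimensional (1-D) Navier--Stokes equations of a freely cooling gas of inelastic hard spheres, with periodic initial data of arbitrary size. Without viscosity and heat conduction, these equations are known to develop integrable density singularities in finite time. We prove that no such singularity exists for the viscous, heat-conducting system: a regular solution can break down only if a mass of at least $m_*$ collapses to a single point. The threshold $m_*$ is independent of the data, and it is infinite for viscoelastic grains. Hence for viscoelastic grains all solutions are global. We also show that they become homogeneous as $t\to\infty$, so that clustering is transient. For a constant restitution coefficient, all solutions of total mass less than $m_*$ are global and obey Haff's law. The proof combines a localized interaction functional, which bounds the number of collisions, with a multiscale estimate of the stress along particle paths, which makes a Kazhikhov type representation of the density available for the viscosity $\mu\sqrt\theta$.
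\end{abstract}

\subjclass[2020]{35Q35, 35B44, 35B40, 76N10, 76T25.}
\keywords{Granular gas, Compressible Navier--Stokes equations, One dimension, Large data, Global-in-time well-posedness, Inelastic collapse, Haff's law.}
\maketitle

\section{Introduction}

A dilute gas of nearly elastic hard spheres in a narrow channel is described by its density $\rho>0$, velocity $u$ and granular temperature $\theta>0$. They satisfy the granular Navier--Stokes equations (see \cite{BP,ELM,MFV}):
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\rho_t+(\rho u)_y=0,\\
&\rho(u_t+uu_y)+(\rho\theta)_y=(\mu\sqrt\theta\,u_y)_y,\\
&c_v\rho(\theta_t+u\theta_y)+\rho\theta u_y
=(\kappa\sqrt\theta\,\theta_y)_y+\mu\sqrt\theta\,u_y^2-\Lambda(\theta)\rho^2\theta^{\frac32}.
\end{aligned}
\right.
\end{equation}
Here $y$ is the position, $t\ge0$ is the time, and $\mu,\kappa,c_v$ are positive constants. The last term is the energy lost in collisions. We assume that
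\begin{equation}\label{Lam}
\Lambda\in C^\infty(0,\infty),\qquad 0\le\Lambda(\theta)\le\bar\Lambda(1+\sqrt\theta)
\end{equation}
for some constant $\bar\Lambda$, and we set
$$\Lambda_0=\limsup_{\theta\to0}\Lambda(\theta).$$

In kinetic theory, $\Lambda$ is proportional to an average of $1-e^2$, where $e$ is the restitution coefficient. Two cases are of main interest. If $e$ is constant, so is $\Lambda$. For viscoelastic grains, $e$ tends to $1$ as the impact speed tends to zero. Then $\Lambda(\theta)$ is of order $\theta^{1/10}$ at low temperature (see \cite{BP}), and $\Lambda_0=0$. As usual for nearly elastic grains, \eqref{euler} uses the transport coefficients of elastic spheres and omits the part of the heat flux that is proportional to $\rho_y$.

We consider \eqref{euler} with $L$-periodic initial data
\begin{equation}\label{data}
(\rho,u,\theta)|_{t=0}=(\rho_0,u_0,\theta_0)\in C^\infty(\mathbb R/L\mathbb Z),\qquad \rho_0>0,\quad\theta_0>0,\quad\int_0^L\rho_0u_0\dd y=0.
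\end{equation}
The last condition only fixes the Galilean frame. Data with $\rho_0,\theta_0$ even and $u_0$ odd describe a channel closed by insulated walls. The total mass, the total energy and the corresponding mean temperature are
$$
M=\int_0^L\rho\dd y,\qquad E(t)=\int_0^L\rho\Big(c_v\theta+\frac{u^2}2\Big)\dd y,\qquad\bar\theta(t)=\frac{E(t)}{c_vM}.
$$
For functions of the mass coordinate $x\in\T=\mathbb R/M\mathbb Z$ we write
$$
\int f=\int_\T f\dd x,\qquad|f|_p=\|f\|_{L^p(\T)},\qquad\osc_If=\sup_If-\inf_If.
$$
A dot denotes the derivative of a function of $t$ alone.

For $\Lambda\equiv0$, system \eqref{euler} is the compressible Navier--Stokes system of an ideal gas. With constant transport coefficients, its global solvability for large data goes back to Kazhikhov--Shelukhin \cite{KS}, whose proof rests on a representation formula for the density. Jenssen--Karper \cite{JK} and Pan--Zhang \cite{PZ} allowed the heat conductivity to depend on $\theta$. When the viscosity is a power $\theta^\alpha$, that formula no longer gives a bound directly. The large data results known to us then need a small or large parameter: $\gamma-1=1/c_v$ is small in Liu--Yang--Zhao--Zou \cite{LYZZ}, $\alpha$ is small in Wang--Zhao \cite{WZ} and Sun--Zhang--Zhao \cite{SZZ}, and the background temperature is large in Chen \cite{Chen}.

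For $\Lambda>0$, the gas cools and its entropy is no longer monotone. When $\Lambda$ is constant, homogeneous states obey Haff's law $E\sim t^{-2}$ \cite{Haff}. In large systems they are unstable and dense clusters form, see Goldhirsch--Zanetti \cite{GZ}. Efrati--Livne--Meerson \cite{ELM} followed this instability numerically in a channel, and found a regime that formally leads to infinite density in finite time. For $\mu=\kappa=0$, Fouxon--Meerson--Assaf--Livne \cite{FMAL} constructed exact solutions whose density blows up like $(T-t)^{-2}$, with an integrable profile at time $T$. Rozanova \cite{Roz} proved the formation of singularities for the same ideal system. On the other hand, Meerson--Fouxon--Vilenkin \cite{MFV} found that heat conduction arrests the blow-up in a reduced low Mach number equation. See also Puglisi--Assaf--Fouxon--Meerson \cite{PAFM}, and Kolvin--Livne--Meerson \cite{KLM} for flows in higher dimensions. For viscoelastic grains, Brilliantov--Salue\~na--Schwager--P\"oschel \cite{BSSP} concluded from simulations and linear analysis that clusters eventually dissolve.

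These works raise two questions about \eqref{euler} itself. Do the density singularities of the ideal equations survive viscosity and heat conduction? Is the clustering of viscoelastic grains transient for all data? As far as we know, no global result for large data has been proved for \eqref{euler} with $\Lambda>0$. We answer the first question in the negative and the second in the affirmative.

\subsection{Global-in-time well-posedness of regular solutions}

\begin{mydef}
A triple $(\rho,u,\theta)$ is called a regular solution of \eqref{euler}--\eqref{data} on $[0,T)$ if it belongs to $C^\infty([0,T)\times\mathbb R/L\mathbb Z)$, satisfies $\rho>0$ and $\theta>0$, and solves the problem pointwise.
\end{mydef}

There is a unique maximal regular solution (Lemma \ref{local}), and we denote its life span by $T^*$. The first result describes the only way in which it can break down.

\begin{thm}\label{th1}
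There is a constant $c_0>0$, depending only on $\mu,\kappa,c_v$, with the following property. Assume \eqref{Lam}--\eqref{data}, and set
$$
m_*=\frac{c_0}{\Lambda_0+\sqrt{\Lambda_0}}\in(0,\infty].
$$
If $T^*<\infty$, then $\rho(t,y)\dd y$ converges weakly as $t\to T^*$ to a measure that has an atom of mass at least $m_*$.
\end{thm}

\begin{rk}
In particular, $\rho$ cannot blow up with an integrable profile, as it does for the ideal equations in \cite{FMAL} or at the first singularity of a generic pressureless flow. Vacuum, zero or infinite temperature, and infinite gradients cannot appear without a collapse either. Any bound for $\int_0^L\rho\log\rho\dd y$ on $[0,T)$ suffices to continue the solution beyond $T$.
\end{rk}

\begin{thm}\label{th2}
Assume \eqref{Lam}--\eqref{data}. If $\Lambda_0=0$, or more generally if $M<m_*$, then \eqref{euler}--\eqref{data} has a unique regular solution on $[0,\infty)$.
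\end{thm}

\begin{rk}
First, there is no restriction on the size or the oscillation of the data, nor on $\mu,\kappa,c_v$ and $L$. For viscoelastic grains, and also for $\Lambda\equiv0$, the mass is arbitrary as well.

Second, for small constant $\Lambda$ the threshold $m_*$ is of order $\Lambda^{-1/2}$. This is also the order of the mass at which the clustering instability sets in \cite{MFV}.

Finally, one case remains open. If $\Lambda_0>0$ and $M\ge m_*$, we do not decide whether the collapse allowed by Theorem \ref{th1} actually occurs.
\end{rk}

\begin{rk}
The hard-sphere exponents matter. For inelastic Maxwell particles, the transport coefficients are $\mu\theta$ and $\kappa\theta$, and the loss term is $\Lambda\rho^2\theta$ with $\Lambda$ constant. In the mass coordinate $x\in\mathbb R$, that system has the exact solution
$$
\rho^{-1}=\theta=\alpha(T-t)+\beta x^2,\qquad u=-\alpha x,\qquad 2\kappa\beta=\Lambda-(c_v+1)\alpha-\mu\alpha^2 .
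$$
For any $\Lambda>0$ and small $\alpha>0$, its density blows up and no atom forms.
\end{rk}

\subsection{Asymptotic behavior}

For viscoelastic grains, all clusters dissolve.

\begin{thm}\label{th3}
Assume \eqref{Lam}--\eqref{data} and $\Lambda_0=0$. Then
$$
\lim_{t\to\infty}\int_0^L\Big(\Big|\rho-\frac ML\Big|+\frac{\rho u^2}{\bar\theta}+\rho\Big|\frac{\theta}{\bar\theta}-1\Big|\Big)\dd y=0 .
$$
If in addition $\Lambda>0$ on $(0,\infty)$, then $E(t)\to0$.
\end{thm}

For constant restitution, Haff's law holds for all data of subcritical mass.

\begin{thm}\label{th4}
Assume \eqref{data}. Let $\Lambda$ be a positive constant and let $M<m_*$. Then there is a constant $C$, depending on the data and the coefficients, such that
$$
C^{-1}(1+t)^{-2}\le E(t)\le C(1+t)^{-2}\qquad\text{for all }t\ge0 .
$$
\end{thm}

The paper is arranged in the following way. In \S2 we pass to Lagrangian coordinates and recall the local theory. Theorems \ref{th1}--\ref{th2} are proved in \S3. We first bound the number of collisions by a two-point functional. It is modelled on the interaction functional of Bony \cite{Bony}, a version of which was used for a 1-D inelastic Boltzmann equation by Benedetto--Pulvirenti \cite{BePu}. We then estimate the exponent in a representation formula of the type of \cite{KS}. This is done by a dyadic decomposition, as in the construction of Young's integral \cite{Young}. The upper bound for $\theta$ comes from a logarithmic argument in the spirit of Brezis--Gallouet \cite{BG}. Theorems \ref{th3}--\ref{th4} are proved in \S4. Three elementary inequalities are collected in the appendix.

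\section{Local-in-time well-posedness}

\subsection{Reformulation}
Let $v=1/\rho$, and let $y(t,x)$ be the position of the particle with mass coordinate $x$, so that
$$y_x=v,\qquad y_t=u,\qquad y(t,x+M)=y(t,x)+L.$$
We introduce the thermal speed $w$, the collision frequency $a$, the total pressure $P$ and the flux $Q$:
$$
w=\sqrt\theta,\qquad a=\frac wv,\qquad P=a(w-\mu u_x),\qquad Q=\kappa a\theta_x .
$$
Then \eqref{euler} is equivalent to the following system on $\T$:
\begin{equation}\label{lag}
v_t=u_x,\qquad u_t+P_x=0,\qquad c_v\theta_t+Pu_x=Q_x-\Lambda\frac{w^3}v .
\end{equation}
Moreover, $\int v=L$ and $\int u=0$. With $k=\kappa/c_v$, the third equation reads
\begin{equation}\label{weq}
w_t=k(aw_x)_x+\sigma,\qquad\sigma=\frac{2\kappa w_x^2+\mu u_x^2-wu_x-\Lambda w^2}{2c_vv}.
\end{equation}

Set $q=P/w=a-\mu u_x/v$. Then $\mu v_t=w-qv$, and therefore
\begin{equation}\label{rep}
v(t,x)=v(t_0,x)\,e^{-\frac1\mu\int_{t_0}^tq\dd\tau}+\frac1\mu\int_{t_0}^tw(s,x)\,e^{-\frac1\mu\int_s^tq\dd\tau}\dd s .
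\end{equation}

We write $U=(u,w)$ and $|U_x|=|u_x|+|w_x|$, and we denote the entropy production by
$$
d=\frac{\mu u_x^2+4\kappa w_x^2}{wv}.
$$
From now on, $C_0$ denotes a constant that depends only on $\mu,\kappa,c_v$. Every smooth function $h=h(U)$ satisfies $h_t+J[h]_x=S[h]$, where
\begin{equation}\label{bal}
J[h]=h_uP-kh_waw_x,\qquad S[h]=(h_u)_xP-k(h_w)_xaw_x+h_w\sigma .
\end{equation}
Since $|U_x|/v\le C_0\sqrt{ad}$, at every point where $w|\nabla h|+w^2|\nabla^2h|\le1$ one has
\begin{equation}\label{JS}
v|J[h]|\le C_0(w+|U_x|),\qquad|S[h]|\le C_0\big(d+\sqrt{ad}+\Lambda a\big).
\end{equation}

Finally, let $I$ be an interval and set $n_I=\int_I|U_x|w^{-1/2}\dd x$. Since $\osc_I\sqrt w\le n_I$,
\begin{equation}\label{oscU}
|U(x)-U(x')|\le\big(\sqrt{w(x)}+n_I\big)n_I\qquad\text{for all }x,x'\in I .
\end{equation}

\subsection{Local existence and continuation}
For $v,\theta>0$, system \eqref{lag} is symmetrizable and hyperbolic--parabolic. The next statement is the standard local theory in $H^s$ with $s>3/2$, see Kawashima \cite{Kaw} and Serre \cite{Serre}. The energy method used there applies without change on $\T$.

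\begin{lem}\label{local}
For smooth data with $v_0>0$ and $\theta_0>0$, system \eqref{lag} has a unique maximal smooth solution with $v>0$ and $\theta>0$. If its life span $T^*$ is finite, then
$$
\sup_{t<T^*}\big(\|(v,u,\theta)(t)\|_{H^2}+|v^{-1}(t)|_\infty+|\theta^{-1}(t)|_\infty\big)=\infty .
$$
\end{lem}

\section{Global-in-time well-posedness}

In this section we prove Theorems \ref{th1}--\ref{th2}. Let $(v,u,\theta)$ be the solution given by Lemma \ref{local}.

\subsection{The estimate of the number of collisions}
Set $\bar v=L/M$, and define
\begin{gather*}
A=\int a,\qquad D=\int d,\qquad Z=\int\Lambda a,\\
X=\int\log\frac{\bar v}v,\qquad Y=c_v\int\log\frac{\bar\theta}\theta,\qquad\HH=X+Y .
\end{gather*}
By Jensen's inequality, $X\ge0$ and $Y\ge0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
n_\T\le C_0\sqrt{LD},\qquad\int\sqrt w\le\sqrt{LA}.
\end{equation}
We begin with the energy and entropy balances.

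\begin{lem}\label{entropy}
It holds that
\begin{equation}\label{EH}
\dot E=-\int\Lambda\frac{w^3}v,\qquad\dot\HH=c_vM\frac{\dot E}E-D+Z\le-D+Z .
\end{equation}
For every $\lambda>\Lambda_0$ there is a constant $C_\lambda$, independent of time, such that
\begin{equation}\label{Z}
Z\le\lambda A-C_\lambda\dot E .
\end{equation}
\end{lem}

\begin{proof}
From \eqref{lag} one gets
$$
\Big(c_v\theta+\frac{u^2}2\Big)_t+(uP-Q)_x=-\Lambda\frac{w^3}v,\qquad
(c_v\log\theta+\log v)_t=\Big(\frac Q\theta\Big)_x+d-\Lambda a,
$$
and \eqref{EH} follows. Choose $\eta>0$ such that $\Lambda\le\lambda$ for $\theta\le\eta$. For $\theta>\eta$ one has $\Lambda a\le\eta^{-1}\Lambda w^3/v$. This gives \eqref{Z}.
\end{proof}

Next we define the interaction functional. For $0<r\le L/2$, let $K_r$ be the $L$-periodic function with $K_r(z)=\sgn(z)(1-|z|/r)_+$ for $|z|\le L/2$. Primes denote values at a second point $x'$. Set
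$$
B_r=\frac1{\sqrt2}\iint K_r(y'-y)\,\phi(U,U')\dd x\dd x',
$$
where
$$
\phi(U,U')=\frac{(u'-u)ww'}{\Delta^3},\qquad\Delta^2=w^2+w'^2+(u-u')^2 .
$$
Clearly $|B_r|\le M^2$.

\begin{lem}\label{bony}
{\rm(i)} Suppose that at time $t$ every interval of length $2r$ in the variable $y$ carries mass at most $m$. Then
\begin{equation}\label{B1}
A+\ddt(\mu X-B_r)\le C_0m\big(D+\sqrt{AD}+Z\big)+C_r\big(1+\sqrt D\big),
\end{equation}
where $C_r$ depends only on $r,L,M,E(0)$ and $\mu,\kappa,c_v$.

{\rm(ii)} At every time, $B=B_{L/2}$ satisfies
\begin{equation}\label{B2}
A-\frac ML\int w+\ddt(\mu X-B)\le C_0\Big((M+M^2)D+M\sqrt{AD}+MZ\Big).
\end{equation}
\end{lem}

\begin{proof}
First, apply \eqref{bal} to $h=\phi(\cdot,U')$. One has
$$|\nabla_U^i\phi|\le C_0w'\Delta^{-1-i}\qquad(i=1,2),$$
so \eqref{JS} holds. At $U=U'$ one has $\phi_u=-1/(2\sqrt2\,w)$ and $\phi_w=0$, so there $J[\phi]=-q/(2\sqrt2)$. Also,
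$$
\partial_x\big(K_r(y'-y)\big)=-2\delta_{x=x'}+\frac vr\mathbf 1_{\{\dist(y,y')<r\}}.
$$
The integrand of $B_r$ is symmetric in $(x,x')$. Hence differentiation in $t$ and integration by parts in $x$ give
\begin{equation}\label{Bdot}
\dot B_r=\int q+\sqrt2\iint K_rS[\phi]+\frac1{\sqrt2\,r}\iint_{\dist(y,y')<r}(\Psi_1+\Psi_2),
\end{equation}
where
$$
\Psi_1=2w^2\phi_u-(u'-u)\phi,\qquad\Psi_2=-2w(\mu\phi_uu_x+k\phi_ww_x).
$$
Here $\int q=A+\mu\dot X$. By \eqref{JS}, the second term of \eqref{Bdot} is bounded in absolute value by $C_0m(D+\sqrt{AD}+Z)$.

Second, $ww'/\Delta^2\le\sqrt{w'/w}$, and thus
$$
\iint|\Psi_2|\le C_0\,n_\T\int\sqrt w .
$$
Moreover $|\Psi_1|\le C_0\Delta$. The energy bounds both $\iint\Delta$ and $\int\sqrt w$. Together with \eqref{CS}, this proves (i).

Finally, take $r=L/2$ and $m=M$. As a function of $(u-u',w,w')$, $\Psi_1$ is homogeneous of degree one and smooth away from the origin, so it is Lipschitz. It equals $-w/\sqrt2$ at $U=U'$. By \eqref{oscU} and \eqref{CS},
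$$
\frac1L\iint\Big(\Big|\Psi_1+\frac w{\sqrt2}\Big|+|\Psi_2|\Big)\le C_0\big(M\sqrt{AD}+M^2D\big)+\frac1L\iint|\Psi_2| .
$$
For the last integral we now use $ww'/\Delta^2\le\sqrt{w'/w}$ only off the diagonal part. More precisely, write
$$\Psi_2=\frac{\mu}{\sqrt2}u_x+\Psi_3 .$$
The first term has integral zero, so $\Psi_2$ may be replaced by $\Psi_3$ in \eqref{Bdot} and in the last inequality. The function $w\nabla_U\phi$ is bounded, homogeneous of degree zero and smooth away from the origin, and it equals $(-1/(2\sqrt2),0)$ at $U=U'$. Hence, by \eqref{oscU},
$$
|\Psi_3|\le C_0|U_x|\min\Big\{1,\frac{|U-U'|}w\Big\}\le C_0|U_x|\frac{n_\T}{\sqrt w}.
$$
Therefore $L^{-1}\iint|\Psi_3|\le C_0L^{-1}Mn_\T^2\le C_0MD$, and (ii) follows.
\end{proof}

We require $2C_0c_0\le1$, with $C_0$ as in \eqref{B1}. One more smallness condition on $c_0$ will appear in \S4. From here until Lemma \ref{second}, we assume that $T=T^*<\infty$ and that
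\begin{equation}\label{NC}
\begin{gathered}
\text{there exist }m<m_*,\ r\in(0,L/2]\text{ and }t_1<T\text{ such that}\\
\int_{z-r}^{z+r}\rho(t,y)\dd y\le m\qquad\text{for all }z\in\mathbb R,\ t\in[t_1,T).
\end{gathered}
\end{equation}
The positive constants $c$ and $C$ may depend on the coefficients, on $T,m,r$, and on the solution restricted to $[0,t_1]$. They are independent of $t\in[0,T)$.

\begin{lem}\label{coll}
It holds that
$$
\sup_{t<T}\HH+\int_0^T\big(A+D+Z+|w|_\infty\big)\dd t\le C .
$$
\end{lem}

\begin{proof}
Since $m<m_*$, there is $\lambda>\Lambda_0$ with $C_0m(2\lambda+\sqrt\lambda)<1$. Let $\tau=\int_{t_1}^tA\dd s$. By Lemma \ref{entropy}, both $\int_{t_1}^tZ\dd s$ and $\HH(t)+\int_{t_1}^tD\dd s$ are at most $\lambda\tau+C$. Integrating \eqref{B1} and using $X\ge0$, one gets
$$
\tau\le C_0m(2\lambda+\sqrt\lambda)\tau+C(1+\sqrt\tau).
$$
Hence $\tau\le C$. Lastly, \eqref{oscU}, \eqref{CS} and $\min w\le C$ give $|w|_\infty\le C(1+D)$.
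\end{proof}

\subsection{The $L^p$ estimates of $v$ and $1/v$}
In view of \eqref{rep}, we need to bound $\int q\dd t$ along a fixed particle path. Fix $x_0$, regard all functions as periodic on $\mathbb R$, and set $\xi=y(t,x)-y(t,x_0)$. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[-\frac12,\frac12]$ and $\chi=0$ outside $(-1,1)$. For $j\ge0$ define
$$
r_j=2^{-j-1}L,\qquad I_j=\{x:|\xi|<r_j\},\qquad\chi_j=\chi(\xi/r_j),\qquad m_j=\int\chi_j .
$$
The interval $I_0$ is one period, and integrals containing $\chi_j$ are taken over it. Notice that $\chi_{j+1}\le\mathbf 1_{I_{j+1}}\le\chi_j$. We also set $I_{-1}=I_0$ and $\chi_{-1}=\chi_0$.

Since $\log(1/|\xi|)\le2v|\xi|^{-1/2}-2\log v$ and $v\dd x=\mathrm d\xi$, Lemma \ref{coll} gives
\begin{equation}\label{summ}
\sum_{j\ge0}m_j\le\int_{I_0}\log_2\frac L{|\xi|}\dd x\le C(1+X)\le C .
\end{equation}

For a smooth function $h$ that satisfies $h_t+J_x=S$, put
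$$
h_j=\frac1{m_j}\int\chi_jh,\qquad F_j[h]=(\chi_j)_xJ+(\chi_j)_t(h-h_j)+\chi_jS .
$$
Then $m_j\dot h_j=\int F_j[h]$. Moreover,
\begin{equation}\label{chi}
|(\chi_j)_x|\le\frac{Cv}{r_j}\mathbf 1_{I_j},\qquad|(\chi_j)_t|\le\frac{C|u-u(t,x_0)|}{r_j}\mathbf 1_{I_j}.
\end{equation}
We call the three parts of $F_j$ the flux, convective and source terms.

\begin{lem}\label{trace}
Let $f_t+J_x=S$ and $0\le s<t<T$. Let $G_j\in C^1([s,t])$ converge uniformly to $G$. Set
$$
\delta_0=G_0,\qquad\delta_j=G_j-G_{j-1}\ \ (j\ge1),\qquad\Phi_j=\frac12\int\sgn(x-x_0)\chi_j(f-f_j).
$$
Then
$$
\Big|\int_s^tG\,J(\cdot,x_0)\dd\tau\Big|\le2\sup_{[s,t]}\sum_j|\Phi_j\delta_j|+\int_s^t\sum_j\Big(|\delta_j|\int|F_j[f]|+|\Phi_j\dot\delta_j|\Big)\dd\tau .
$$
\end{lem}

\begin{proof}
Let $s_j=m_j^{-1}\int\sgn(x-x_0)\chi_j\in[-1,1]$. Integration by parts on both sides of $x_0$ gives
$$
\dot\Phi_j=J(\cdot,x_0)+\frac12\int\big(\sgn(x-x_0)-s_j\big)F_j[f].
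$$
Multiply by $\delta_j$, integrate by parts in time, and sum over $j$.
\end{proof}

We use this lemma twice. The first application needs only Lemma \ref{coll}, but it loses a logarithm.

\begin{lem}\label{logq}
For $t_0<T$, let $\nu(x)=\int_{t_0}^T(a+d+\Lambda a)(t,x)\dd t$. Then, for all $x_0\in\T$ and $t_0\le s<t<T$,
$$
\Big|\int_s^tq(\tau,x_0)\dd\tau\Big|\le C_1+C_1\int\nu(x)\log\frac M{\dist(x,x_0)}\dd x,
$$
where $C_1$ is independent of $t_0,x_0,s,t$.
\end{lem}

\begin{proof}
\textbf{Step 1:} localization in the state space. Take $\beta\in C_c^\infty(-1,1)$ with $\sum_{l\in\mathbb Z}\beta(\cdot-l)=1$, and take $\tilde\beta\in C_c^\infty(-2,2)$ with $\tilde\beta=1$ on $[-1,1]$. For $\alpha=(n,l)\in\mathbb Z^2$ define
\begin{align*}
f^\alpha&=(2^{-n}u-l)\,\tilde\beta(\log_2w-n)\,\tilde\beta(2^{-n}u-l),\\
g^\alpha&=2^nw^{-1}\,\beta(\log_2w-n)\,\beta(2^{-n}u-l).
\end{align*}
Let $\mathbf 1_\alpha$ be the indicator function of $\{|\log_2w-n|<2,\ |2^{-n}u-l|<2\}$. Then $\sum_\alpha\mathbf 1_\alpha\le16$, and
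\begin{equation}\label{cell}
|h|+w|\nabla h|+w^2|\nabla^2h|\le C\mathbf 1_\alpha\qquad\text{for }h=f^\alpha,\ g^\alpha .
\end{equation}
On the support of $g^\alpha$ one has $J[f^\alpha]=2^{-n}P$. Therefore
$$q=\sum_\alpha g^\alpha J[f^\alpha],$$
and only finitely many terms are nonzero on $[s,t]\times\T$. We apply Lemma \ref{trace} with $f=f^\alpha$ and $G_j=g^\alpha_j$, and we sum over $\alpha$. By \eqref{cell},
$$|\delta^\alpha_j|\le C,\qquad\sum_\alpha|\Phi^\alpha_j|\le Cm_j .$$
So the terms $\Phi_j^\alpha\delta_j^\alpha$ are controlled by \eqref{summ}. It remains to estimate the sum over $\alpha$ and $j$ of
\begin{equation}\label{rem}
|\delta^\alpha_j|\int|F_j[f^\alpha]|+|\Phi^\alpha_j|\,\Big|\int\Big(\frac{F_j[g^\alpha]}{m_j}-\frac{F_{j-1}[g^\alpha]}{m_{j-1}}\Big)\Big|,
\end{equation}
where the term with index $j-1$ is absent for $j=0$.

\textbf{Step 2:} the flux and convective terms. Set
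$$
H=\sqrt w+\frac{|U_x|}{\sqrt w}\le C\sqrt{v(a+d)},\qquad N_j=\int_{I_{j-1}}H\dd x,\qquad N_j^\alpha=\int_{I_{j-1}}\mathbf 1_\alpha H\dd x .
$$
For $h=f^\alpha,g^\alpha$, \eqref{cell} and \eqref{JS} give
$$
|h|+|h_x|\le C2^{-n/2}\mathbf 1_\alpha H,\qquad v|J[h]|\le C2^{n/2}\mathbf 1_\alpha H .
$$
Now $|\Phi^\alpha_j|\le m_j\osc_{I_j}f^\alpha$, and $|\delta^\alpha_j|\le\osc_{I_{j-1}}g^\alpha$ for $j\ge1$. Also $|\delta_0^\alpha|\le C\int(|g^\alpha|+|g^\alpha_x|)$. Hence
$$|\delta_j^\alpha|+|\Phi_j^\alpha|/m_j\le C2^{-n/2}N_j^\alpha\qquad(j\ge0).$$
By \eqref{chi}, the flux terms in \eqref{rem} are at most $Cr_j^{-1}(N_j^\alpha)^2$. Their sum over $\alpha$ is at most $Cr_j^{-1}N_j^2$.

Since $\sum_\alpha(|f^\alpha|+|g^\alpha|)\le C$, the sum over $\alpha$ of the convective terms is at most
$$
\frac C{r_j}\int_{I_{j-1}}|u-u(t,x_0)|\dd x\le\frac C{r_j}\int_{I_{j-1}}(\sqrt w+N_j)N_j\dd x\le\frac C{r_j}N_j^2,
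$$
where we used \eqref{oscU}. By Lemma \ref{hardy}, $\sum_jr_j^{-1}N_j^2\le C(A+D)$, which is integrable in time.

\textbf{Step 3:} the source terms. Let $\epsilon_0=1$, and let $\epsilon_j=1-m_j/m_{j-1}$ for $j\ge1$. Then
$$
g_{j-1}^\alpha=(1-\epsilon_j)g_j^\alpha+\frac1{m_{j-1}}\int(\chi_{j-1}-\chi_j)g^\alpha,
$$
so $|\delta_j^\alpha|\le C\epsilon_j$. Moreover,
$$
m_j\Big|\frac{\chi_j}{m_j}-\frac{\chi_{j-1}}{m_{j-1}}\Big|\le\epsilon_j\chi_j+(\chi_{j-1}-\chi_j).
$$
By \eqref{JS} and \eqref{cell}, the sum over $\alpha$ and $j$ of the source terms is at most
$$
C\int\Big(1+\sum_j\epsilon_j\chi_j\Big)(a+d+\Lambda a).
$$
Let $x\in I_i\setminus I_{i+1}$. Then $\chi_j(x)=0$ for $j>i$. If $i\ge1$, then also $m_{i-1}\ge|I_i|\ge|x-x_0|$. Since $\epsilon_j\le\log(m_{j-1}/m_j)$ for $j\ge1$, it follows that
$$
\sum_j\epsilon_j\chi_j(x)\le2+\log\frac M{\dist(x,x_0)}.
$$
This bound does not depend on time. Integrating over $[s,t]$ gives the lemma.
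\end{proof}

\begin{lem}\label{Lp}
For every $p<\infty$, it holds that $\sup_{t<T}(|v|_p+|v^{-1}|_p)<\infty$.
\end{lem}

\begin{proof}
By Lemma \ref{coll}, one can choose $t_0$ such that $pC_1|\nu|_1\le\mu/2$. For $t\ge t_0$, \eqref{rep}, Lemmas \ref{coll} and \ref{logq}, and Jensen's inequality yield
$$
(v+v^{-1})^p(t,x_0)\le C(p,t_0)\int\Big(\frac M{\dist(x,x_0)}\Big)^{1/2}\frac{\nu(x)}{|\nu|_1}\dd x .
$$
The right-hand side is integrable in $x_0$. On $[0,t_0]$ the solution is smooth.
\end{proof}

In what follows, $c$ and $C$ may also depend on the bounds in Lemma \ref{Lp}.

\subsection{The $L^\infty$ estimate of $u$ and the moments of $\theta$}

\begin{lem}\label{mom}
There is $\lambda_1>0$ such that
\begin{equation}\label{expm}
\sup_{t<T}\Big(|u|_\infty+\int e^{\lambda_1\theta}\Big)\le C .
\end{equation}
Moreover, for every $n\ge0$,
\begin{equation}\label{wd}
\int_0^T\!\!\int(w+w^{-1})^n\,\frac{(1+|U_x|+v^{-1})^2}v\dd t<\infty .
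\end{equation}
\end{lem}

\begin{proof}
First, multiply \eqref{weq} by $-nw^{-n-1}$ with $n\ge2$. By \eqref{Lam} and Young's inequality,
$$
\ddt\int w^{-n}+c\int w^{-n}d\le C_n\int(1+\Lambda)\frac{w^{1-n}}v\le C_n\int(1+w^{-n}+v^{-n}).
$$
Lemma \ref{Lp} and Gronwall's inequality give
\begin{equation}\label{neg}
\sup_{t<T}\int w^{-n}+\int_0^T\!\!\int w^{-n}d\dd t<\infty .
\end{equation}
In particular, Lemma \ref{emb} applies with $b=1/v$ and with $b=a$.

Second, integrate \eqref{weq} over $[0,t]\times\T$. Since
$$\int\frac{w^2}v\le|w|_\infty|w|_2|v^{-1}|_2\le C|w|_\infty,\qquad\int\Lambda\frac{w^2}v\le Z-\dot E,$$
one obtains $\int_0^T\!\int|U_x|^2/v\dd t\le C$. By Lemma \ref{emb}, $w\in L^p((0,T)\times\T)$ for all $p<6$. Hence
$$
V=w^3/v\in L^{7/4}((0,T)\times\T).
$$

Third, $u_t=(\mu au_x-aw)_x$. For $l\ge|u_0|_\infty$, let $\psi(l)$ be the measure of $\{u>l\}$ in $(0,T)\times\T$. Testing with $f=(u-l)_+$ gives
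$$
\sup_{t<T}|f|_2^2+\int_0^T\!\!\int af_x^2\dd t\le C\iint_{\{u>l\}}V\dd x\dd t\le C\psi(l)^{3/7}.
$$
By Lemma \ref{emb} with $p=5$, it follows that $\psi(l')\le C(l'-l)^{-5}\psi(l)^{15/14}$ for $l'>l$. So $u\le C$ by Lemma \ref{stamp}. The same argument applies to $-u$.

Finally, $z=c_v\theta+u^2$ satisfies
$$
z_t=\big(kaz_x+2(\mu-k)auu_x-2awu\big)_x+awu_x-\mu au_x^2-\Lambda V .
$$
Since $u$ is bounded, for $0<\lambda\le1$ one gets
$$
\ddt\int e^{\lambda z}+\lambda\int ae^{\lambda z}(k\lambda z_x^2+\mu u_x^2)\le C\lambda\int ae^{\lambda z}\big(\lambda|z_x|(|u_x|+w)+w|u_x|\big),
$$
with $C$ independent of $\lambda$. Fix $\lambda$ so small that the term $\lambda|z_x||u_x|$ is absorbed. Then $f=e^{\lambda z/2}$ satisfies
$$
\ddt\int f^2+c\int a(f_x^2+f^2u_x^2)\le C\int Vf^2 .
$$
On $(t_0,t)\times\T$, the integral of $Vf^2$ is at most $\|V\|_{L^{7/4}}\|f\|_{L^{14/3}}^2$. If $t_0$ is close to $T$, the first factor is small, and this term is absorbed by Lemma \ref{emb}. This proves \eqref{expm} with $\lambda_1=c_v\lambda$, and also
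$$\int_0^T\!\!\int ae^{\lambda_1\theta}(u_x^2+\theta_x^2)\dd t\le C .$$
We use this bound where $w\ge1$ and \eqref{neg} where $w\le1$. Together with Lemma \ref{Lp} and \eqref{expm}, they give \eqref{wd}.
\end{proof}

\subsection{The $L^\infty$ estimates of $v$, $1/v$ and $1/\theta$}
The logarithm in Lemma \ref{logq} came from the source terms. We now remove it by averaging the momentum and the energy, whose sources contain no derivatives.

\begin{lem}\label{Linf}
It holds that $c\le v\le C$ and $w\ge c$ on $[0,T)\times\T$.
\end{lem}

\begin{proof}
Let $\mathcal E=c_v\theta+u^2/2$. Its flux is $uP-Q$ and its source is $-\Lambda w^3/v$. Define
$$
\Theta_j=\frac1{c_v}\Big(\mathcal E_j-\frac{u_j^2}2\Big)=\frac1{m_j}\min_{b\in\mathbb R}\int\chi_j\Big(\theta+\frac{(u-b)^2}{2c_v}\Big).
$$
We apply Lemma \ref{trace} with $f=u$, $J=P$, $S=0$ and $G_j=\Theta_j^{-1/2}$. Then $G=1/w(\cdot,x_0)$, so $GJ(\cdot,x_0)=q(\cdot,x_0)$.

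First, the Cauchy--Schwarz inequality gives $|\Phi_j|\le Cm_j\sqrt{\Theta_j}$. Also $m_j\Theta_j\le m_{j-1}\Theta_{j-1}$. Hence $|\Phi_0\delta_0|\le Cm_0$, and $|\Phi_j\delta_j|\le Cm_{j-1}$ for $j\ge1$. By \eqref{summ}, $\sum_j|\Phi_j\delta_j|\le C$.

Second, set
$$
\omega=w+w^{-1},\qquad\Gamma=1+|U_x|+v^{-1},\qquad\Omega_j=\sup_{I_{j-1}}\omega .
$$
Let $o_0=\Omega_0$, and let $o_j=\osc_{I_{j-1}}u+\osc_{I_{j-1}}w$ for $j\ge1$. Since $u$ is bounded, for $i\in\{j-1,j\}$ with $i\ge0$ one has
\begin{gather*}
\Theta_i\ge\Omega_j^{-2},\qquad|\delta_j|\le C\Omega_j^4o_j,\qquad|\Phi_j|\le Cm_jo_j,\\
\int|F_i[u]|\le\frac{C\Omega_j^2}{r_j}\int_{I_{j-1}}\Gamma\dd x,\qquad\int|F_i[\mathcal E]|\le\frac{C\Omega_j^4}{r_j}\int_{I_{j-1}}\Gamma\dd x .
\end{gather*}
Since $c_vm_i\dot\Theta_i=\int(F_i[\mathcal E]-u_iF_i[u])$, these bounds give
$$
|\delta_j|\int|F_j[u]|+|\Phi_j\dot\delta_j|\le\frac{C\Omega_j^7o_j}{r_j}\int_{I_{j-1}}\Gamma\dd x .
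$$

We claim that $\Omega_j^7o_j\le C\int_{I_{j-1}}\omega^9\Gamma\dd x$. Notice that $|(\omega^8)_x|\le8\omega^9\Gamma$. This proves the claim for $j=0$. Let $j\ge1$. If $\omega\ge\Omega_j/2$ on $I_{j-1}$, the claim follows from $o_j\le\int_{I_{j-1}}\Gamma\dd x$. Otherwise $\Omega_j^8\le2\osc_{I_{j-1}}\omega^8$, and it follows from $o_j\le C\Omega_j$.

By the claim, Lemma \ref{hardy} and \eqref{wd},
$$
\Big|\int_s^tq(\tau,x_0)\dd\tau\Big|\le C+C\int_0^T\!\!\int\frac{\omega^{18}\Gamma^2}v\dd\tau\le C .
$$
So \eqref{rep} and Lemma \ref{coll} give $c\le v\le C$.

Finally, at a spatial minimum of $w$ one has $w\le C$, and \eqref{weq} gives $w_t\ge-Cw^2$ there. Hence $w\ge c$.
\end{proof}

\subsection{The $L^\infty$ estimate of $\theta$ and the first order estimates}
Fix $T'<T$, and set
$$W=\max\Big\{2,\max_{[0,T']\times\T}w\Big\}.$$
The constants in this subsection are independent of $T'$ and $W$. We first need a H\"older estimate for $u$ whose exponent is only polynomially small in $W$.

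\begin{lem}\label{holder}
For $t\le T'$, $x_0\in\T$ and $0<\varepsilon\le1$, it holds that
$$\osc_{|x-x_0|<\varepsilon}u(t,\cdot)\le CW^{1/2}\varepsilon^{c/W}.$$
\end{lem}

\begin{proof}
Write $u_t=(bu_x)_x-(aw)_x$ with $b=\mu a$. Here $|aw|_2\le C$, and $b_0\le b\le b_1$ with $b_0=c$ and $b_1=CW\ge1$. Let $\gamma=b_0/(4b_1)$.

First, let $z_t=(bz_x)_x$ on $[s,t]\times\T$. Then $(z_x)_t=(bz_x)_{xx}$, and hence $|z_x|_t\le(b|z_x|)_{xx}$ in the sense of distributions. With $\varsigma=\varepsilon^2+t-\tau$, the function
$$\varphi(\tau,x)=\varsigma^{-\gamma/2}\exp\Big(-\frac{(x-x_0)^2}{4b_1\varsigma}\Big)$$
satisfies $\varphi_\tau+b\varphi_{xx}\le(\gamma-b_0/b_1)\varphi/(2\varsigma)\le0$ on $[s,t]\times\mathbb R$. So $\int_{\mathbb R}|z_x|\varphi\dd x$ is nonincreasing. By the Cauchy--Schwarz inequality, the periodicity of $z$ and $\gamma\le1/4$,
\begin{equation}\label{hom}
\osc_{|x-x_0|<\varepsilon}z(t,\cdot)\le Cb_1^{1/2}\varepsilon^\gamma(\varepsilon^2+t-s)^{1/8}|z_x(s)|_2 .
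\end{equation}

Second, let $\tau_i=2^{-i}t$. Let $z^0$ solve the homogeneous equation with datum $u_0$. For $i\ge1$, let $z^i$ solve
$$z^i_t=(bz^i_x)_x-\mathbf 1_{(t-2\tau_i,\,t-\tau_i)}(aw)_x,\qquad z^i(0)=0 .$$
The energy estimate shows that $u(t)=\sum_{i\ge0}z^i(t)$ in $L^2$, and that
$$\sup_{[0,t]}|z^i|_2^2+\int_0^t|z_x^i|_2^2\dd\tau\le C\tau_i\qquad(i\ge1).$$
So there is $s\in(t-\tau_i,t)$ with $|z^i_x(s)|_2\le C$.

If $\tau_i\ge\varepsilon^2$, then \eqref{hom} bounds the oscillation of $z^i(t)$ by $Cb_1^{1/2}\varepsilon^\gamma\tau_i^{1/8}$. If $\tau_i<\varepsilon^2$, we use $\int z^i=0$ and the maximum principle:
$$|z^i(t)|_\infty\le|z^i(s)|_\infty\le C|z^i(s)|_2^{1/2}|z^i_x(s)|_2^{1/2}\le C\tau_i^{1/4}.$$
For $z^0$ we use \eqref{hom} with $s=0$. Summing over $i$ gives the bound $Cb_1^{1/2}\varepsilon^\gamma+C\varepsilon^{1/2}$, and the lemma follows.
\end{proof}

\begin{lem}\label{first}
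It holds that
$$\sup_{t<T}\big(|\theta|_\infty+|P|_2+|Q|_2\big)+\int_0^T\big(|P_x|_2^2+|Q_x|_2^2\big)\dd t\le C .$$
\end{lem}

\begin{proof}
First, by \eqref{lag},
$$\Big(\frac{vP}w\Big)_t=w_t+\mu P_{xx},\qquad(vQ)_t=\kappa(w\theta_t)_x .$$
Multiplying these equations by $P$ and $Q$ respectively, one obtains
\begin{align*}
\frac12\ddt\int\frac{vP^2}w+\mu\int P_x^2&=\int Pw_t-\frac12\int P^2\Big(\frac{u_x}w-\frac{vw_t}{w^2}\Big),\\
\frac12\ddt\int vQ^2+k\int wQ_x^2&=k\int w\Big(Pu_x+\Lambda\frac{w^3}v\Big)Q_x-\frac12\int u_xQ^2 .
\end{align*}
On $[0,T']$ one has $|u_x|\le C(W+|P|)$ and $|w_t|\le C(|Q_x|+P^2+W^4)$. For any $\epsilon>0$, the Gagliardo--Nirenberg inequality gives
$$\int|u_x|Q^2\le\epsilon|Q_x|_2^2+C_\epsilon(1+|u_x|_2^2)|Q|_2^2 .$$
Hence $\mathcal X=\int(vP^2/w+vQ^2)$ satisfies
\begin{equation}\label{Xeq}
\dot{\mathcal X}+c\big(|P_x|_2^2+|Q_x|_2^2\big)\le W^{C}\big(1+|P|_4^4\big)+C(1+|u_x|_2^2)\mathcal X .
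\end{equation}

Second, let $\tilde u$ be a mollification of $u$ at scale $\varepsilon$. Then $|\tilde u_x|\le C/\varepsilon$. By Lemma \ref{holder}, $|u-\tilde u|\le\eta$, where $\eta=CW^{1/2}\varepsilon^{c/W}$. Since $vP/w=w-\mu u_x$,
$$
\int\frac{vP^4}w=\int P^3(w-\mu\tilde u_x)+3\mu\int P^2P_x(u-\tilde u).
$$
By Young's inequality,
$$|P|_4^4\le CW^2\eta^2|P_x|_2^2+CW^4(W+\varepsilon^{-1})^4 .$$
Choose $\varepsilon=W^{-C'W}$, with $C'$ so large that the first term is absorbed in \eqref{Xeq}. By \eqref{wd} and Lemma \ref{Linf}, $\int_0^T|u_x|_2^2\dd t\le C$. So Gronwall's inequality yields
\begin{equation}\label{WlogW}
\sup_{[0,T']}\big(\mathcal X+|\theta_x|_2^2\big)+\int_0^{T'}\big(|P_x|_2^2+|Q_x|_2^2\big)\dd t\le e^{CW\log W}.
\end{equation}

Finally, suppose $W>2$. Then $\theta=W^2$ at some point of $[0,T']\times\T$. By \eqref{WlogW}, at that time $\theta\ge W^2-1$ on an interval of length at least $e^{-CW\log W}$. Then \eqref{expm} gives
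$$\lambda_1(W^2-1)\le C+CW\log W .$$
Thus $W\le C$, uniformly in $T'$, and the lemma follows from \eqref{WlogW}.
\end{proof}

\subsection{The second order estimates}

\begin{lem}\label{second}
It holds that $\sup_{t<T}\|(v,u,\theta)\|_{H^2}\le C$.
\end{lem}

\begin{proof}
By Lemmas \ref{Linf} and \ref{first}, $u_x,\theta_x\in L^\infty(0,T;L^2)$ and $q,\,Q/w\in L^2(0,T;H^1)$. The equation
$$\mu v_{xt}=w_x-q_xv-qv_x$$
then gives $v_x\in L^\infty(0,T;L^2)$. Since $\mu u_x=w-qv$ and $\kappa\theta_x=vQ/w$, it follows that $u_x,\theta_x\in L^2(0,T;H^1)$.

Write $\mathcal U=(v,u,\theta)$ and $\mathcal V=(u,\theta)$. Apply $\partial_x^2$ to \eqref{lag}, multiply by $\mathcal U_{xx}$, and integrate by parts once in the last two equations. The variables $v,\theta$ stay in a compact subset of $(0,\infty)$, so
$$
\ddt\int(v_{xx}^2+u_{xx}^2+c_v\theta_{xx}^2)+c|\mathcal V_{xxx}|_2^2\le C\int\Big(|\mathcal U_x|^2|\mathcal V_{xx}|^2+(1+|\mathcal V_x|^2)\big(1+|\mathcal U_x|^4+|\mathcal U_{xx}|^2\big)\Big).
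$$
Since $|\mathcal U_x|_2\le C$, the right-hand side is at most
$$\frac c2|\mathcal V_{xxx}|_2^2+C(1+|\mathcal V_x|_\infty^2)(1+|\mathcal U_{xx}|_2^2).$$
As $|\mathcal V_x|_\infty^2$ is integrable in time, Gronwall's inequality gives the result.
\end{proof}

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}
Let $T^*<\infty$. For any periodic Lipschitz function $\varphi$,
\begin{equation}\label{lip}
\Big|\ddt\int_0^L\rho\varphi\dd y\Big|\le\sqrt{2ME(0)}\,\|\varphi'\|_{L^\infty}.
\end{equation}
So $\rho(t,y)\dd y$ converges weakly to a measure $\rho_*$ of mass $M$ as $t\to T^*$.

Suppose that every atom of $\rho_*$ has mass less than $m_*$. Choose $0<m'<m<m_*$, with $m'$ larger than the mass of the largest atom. By compactness, there is $r\in(0,L/4)$ such that $\rho_*([z-2r,z+2r])\le m'$ for all $z$. Apply \eqref{lip} to a piecewise linear function that equals $1$ on $[z-r,z+r]$ and $0$ outside $[z-2r,z+2r]$, modulo $L$. This shows that \eqref{NC} holds with $t_1$ close to $T^*$. Then Lemmas \ref{Linf} and \ref{second} contradict Lemma \ref{local}. This proves Theorem \ref{th1}.

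No atom has mass larger than $M$. Hence $T^*=\infty$ whenever $M<m_*$, which is Theorem \ref{th2}. \qed

\section{Asymptotic behavior}

In this section the solution is global, and all constants are independent of time. We use only Lemmas \ref{entropy} and \ref{bony}\,(ii). Write $\bar w=\sqrt{\bar\theta}$, so that $\int w\le M\bar w$.

\begin{lem}\label{lyap}
For every $\delta>0$ there are $c_\delta,C_\delta>0$, depending only on $\delta,\mu,\kappa,c_v$, with the following property. If $N\ge C_\delta(M+M^2)$, then $\mathcal L=N\HH+\mu X-B$ satisfies
$$
\dot{\mathcal L}\le-c_\delta A+2NZ+\frac{M^2}L\bar w\,\mathbf 1_{\{\HH<2\delta M\}} .
$$
\end{lem}

\begin{proof}
Let $\underline w=\min_\T w$. By \eqref{oscU} and \eqref{CS},
\begin{equation}\label{osc4}
\osc_\T u+\osc_\T w\le C_0\big(\sqrt{\underline wLD}+LD\big).
\end{equation}
We estimate the term $\frac ML\int w$ in \eqref{B2}. It is always at most $M^2\bar w/L$. If $\HH\ge2\delta M$, one of the following two cases occurs.

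\textbf{Case 1:} $X\ge\delta M$. By Jensen's inequality, $A\ge e^\delta M^2\underline w/L$. So \eqref{osc4} gives
$$\frac ML\int w\le e^{-\delta}A+C_0\big(M\sqrt{AD}+M^2D\big).$$

\textbf{Case 2:} $Y\ge\delta M$. Then $\underline w\le e^{-\delta/(2c_v)}\bar w$. Since $\int u=0$, one also has
$$\bar w\le\underline w+C_0\big(\osc_\T u+\osc_\T w\big).$$
By \eqref{osc4}, $\bar w\le C_\delta LD$, and hence $\frac ML\int w\le C_\delta M^2D$.

Inserting these bounds into \eqref{B2} and using Young's inequality, one gets
$$
\ddt(\mu X-B)\le-c_\delta A+C_\delta(M+M^2)(D+Z)+\frac{M^2}L\bar w\,\mathbf 1_{\{\HH<2\delta M\}}.
$$
It remains to add $N\dot\HH\le-ND+NZ$.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}
First, we show that $\int_0^\infty A\dd t=\infty$. Otherwise $\int_0^\infty Z\dd t<\infty$ by \eqref{Z}. By \eqref{EH}, $\HH-c_vM\log E$ is then bounded above, so $\HH\le C$ and $E\ge c$. But Jensen's inequality gives
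$$A\ge\frac{M^2}L\bar w\,e^{-Y/(2c_vM)}\ge c,$$
which is a contradiction.

Second, fix $\delta$ and $N$ as in Lemma \ref{lyap}. Since $\Lambda_0=0$, we may use \eqref{Z} with $\lambda=c_\delta/(4N)$. This gives
$$\ddt(\mathcal L+2NC_\lambda E)\le-\frac{c_\delta}2A\qquad\text{whenever }\HH\ge2\delta M .$$
Since $\mathcal L\ge-M^2$, there are arbitrarily large times at which $\HH<2\delta M$. Let $t$ be large with $\HH(t)>2\delta M$, and let $s$ be the last time before $t$ with $\HH(s)=2\delta M$. Then
$$N\HH(t)\le2\delta M(N+\mu)+2M^2+2NC_\lambda\big(E(s)-E(t)\big).$$
Here $s\to\infty$ as $t\to\infty$, and $E$ converges. Letting $t\to\infty$, then $N\to\infty$, and then $\delta\to0$, we find that $\HH(t)\to0$.

Finally, with $\eta(z)=z-1-\log z$,
$$\HH=\int\Big(\eta\Big(\frac v{\bar v}\Big)+\frac{u^2}{2\bar\theta}+c_v\,\eta\Big(\frac\theta{\bar\theta}\Big)\Big).$$
Since $|z-1|\le C\big(\eta(z)+\sqrt{\eta(z)}\big)$ and $|v-\bar v|\dd x=\bar v|\rho-M/L|\dd y$, the first assertion follows.

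Now let $\Lambda>0$ on $(0,\infty)$, and suppose that $E$ has a positive limit. Then $v$ and $\theta$ converge in measure to positive constants. By \eqref{EH}, $\dot E\le-c$ for large $t$, which is impossible. \qed

\subsection{Proof of Theorem \ref{th4}}
Apply Lemma \ref{lyap} with $\delta=1$ and $N=C_\delta(M+M^2)$. Now $Z=\Lambda A$, and $M<m_*$ implies $(M+M^2)\Lambda\le c_0+c_0^2$. Our last condition on $c_0$ is $4C_\delta(c_0+c_0^2)\le c_\delta$ for $\delta=1$. Then
$$\dot{\mathcal L}\le-\frac{c_\delta}2A+\frac{M^2}L\bar w\,\mathbf 1_{\{\HH<2M\}} .$$
So $\mathcal L$ and $\HH$ are bounded on $[0,\infty)$. Since $\bar w$ is nonincreasing, it also follows that
\begin{equation}\label{Abd}
\int_s^tA\dd\tau\le C+C(t-s)\bar w(s)\qquad\text{for }0\le s<t .
\end{equation}

First, by Jensen's inequality,
$$-\dot E=\Lambda\int\frac{w^3}v\ge\Lambda\frac{M^2}L\bar w^3e^{-3Y/(2c_vM)}\ge cE^{3/2}.$$
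Hence $E(t)\le C(1+t)^{-2}$.

Second, the identity in \eqref{EH}, the bound on $\HH$ and \eqref{Abd} give a constant $C_2>0$ such that
$$\log\frac{\bar w(s)}{\bar w(t)}\le C_2\big(1+(t-s)\bar w(s)\big).$$
Fix $t$. Either $\bar w(t)\ge e^{-2C_2}\bar w(0)$, or there is $s<t$ with $\bar w(s)=e^{2C_2}\bar w(t)$. In the second case, the last inequality gives $t\,\bar w(t)\ge e^{-2C_2}$. In both cases $E(t)\ge c(1+t)^{-2}$. \qed

\appendix

\section{Basic lemmas}

The first lemma is a discrete Hardy inequality. We use the notation of \S3.2.

\begin{lem}\label{hardy}
For every periodic function $h\ge0$, it holds that
$$\sum_{j\ge0}\frac1{r_j}\Big(\int_{I_{j-1}}\sqrt{vh}\dd x\Big)^2\le C\int h,$$
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $e_i=\int_{I_i\setminus I_{i+1}}h\dd x$. Since $\int_{I_i\setminus I_{i+1}}v\dd x=r_i$,
$$r_j^{-1/2}\int_{I_j}\sqrt{vh}\dd x\le\sum_{i\ge j}2^{-(i-j)/2}\sqrt{e_i}.$$
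Apply Young's convolution inequality in $\ell^2$, and use $r_{j-1}=2r_j$ and $I_{-1}=I_0$.
\end{proof}

The second is a weighted parabolic embedding.

\begin{lem}\label{emb}
Let $T<\infty$, and let $b>0$ satisfy $\sup_{t<T}|b^{-1}|_n<\infty$ for all $n<\infty$. Then for $1\le p<6$ and $0\le s<t\le T$,
$$\|f\|_{L^p((s,t)\times\T)}^2\le C\Big(\sup_{(s,t)}|f|_2^2+\int_s^t\!\!\int bf_x^2\dd\tau\Big),$$
where $C$ is independent of $f$, $s$ and $t$.
\end{lem}

\begin{proof}
It suffices to consider $p=8-4/\beta$ with $1<\beta<2$. H\"older's inequality gives $|f_x|_\beta^2\le C\int bf_x^2$. The Gagliardo--Nirenberg inequality gives $|f|_p^p\le C|f|_2^{p-2}(|f|_2+|f_x|_\beta)^2$. Integrate in time.
\end{proof}

The last one is Stampacchia's iteration lemma.

\begin{lem}[\cite{Stam}]\label{stamp}
Let $\psi:[l_0,\infty)\to[0,\infty)$ be nonincreasing. Suppose that for some $p>0$ and $\beta>1$,
$$\psi(l')\le C(l'-l)^{-p}\psi(l)^\beta\qquad\text{for all }l'>l\ge l_0 .$$
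Then $\psi(l)=0$ for some finite $l$.
\end{lem}

\begin{thebibliography}{99}

\bibitem{BePu} D. Benedetto and M. Pulvirenti, On the one-dimensional Boltzmann equation for granular flows, \emph{M2AN Math. Model. Numer. Anal.} 35 (2001), 899--905.

\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1987), Exp. XVI.

\bibitem{BG} H. Brezis and T. Gallouet, Nonlinear Schr\"odinger evolution equations, \emph{Nonlinear Anal.} 4 (1980), 677--681.

\bibitem{BP} N. V. Brilliantov and T. P\"oschel, \emph{Kinetic Theory of Granular Gases}, Oxford University Press, 2004.

\bibitem{BSSP} N. Brilliantov, C. Salue\~na, T. Schwager and T. P\"oschel, Transient structures in a granular gas, \emph{Phys. Rev. Lett.} 93 (2004), 134301.

\bibitem{Chen} H. Chen, Global strong solution to one-dimensional full compressible Navier--Stokes equations with temperature-dependent transport coefficients, arXiv:2612.30955.

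\bibitem{ELM} E. Efrati, E. Livne and B. Meerson, Hydrodynamic singularities and clustering in a freely cooling inelastic gas, \emph{Phys. Rev. Lett.} 94 (2005), 088001.

\bibitem{FMAL} I. Fouxon, B. Meerson, M. Assaf and E. Livne, Formation of density singularities in ideal hydrodynamics of freely cooling inelastic gases: a family of exact solutions, \emph{Phys. Fluids} 19 (2007), 093303.

\bibitem{GZ} I. Goldhirsch and G. Zanetti, Clustering instability in dissipative gases, \emph{Phys. Rev. Lett.} 70 (1993), 1619--1622.

\bibitem{Haff} P. K. Haff, Grain flow as a fluid-mechanical phenomenon, \emph{J. Fluid Mech.} 134 (1983), 401--430.

\bibitem{JK} H. K. Jenssen and T. K. Karper, One-dimensional compressible flow with temperature dependent transport coefficients, \emph{SIAM J. Math. Anal.} 42 (2010), 904--930.

\bibitem{Kaw} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, Ph.D. thesis, Kyoto University, 1983.

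\bibitem{KS} A. V. Kazhikhov and V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, \emph{J. Appl. Math. Mech.} 41 (1977), 273--282.

\bibitem{KLM} I. Kolvin, E. Livne and B. Meerson, Navier--Stokes hydrodynamics of thermal collapse in a freely cooling granular gas, \emph{Phys. Rev. E} 82 (2010), 021302.

\bibitem{LYZZ} H. Liu, T. Yang, H. Zhao and Q. Zou, One-dimensional compressible Navier--Stokes equations with temperature dependent transport coefficients and large data, \emph{SIAM J. Math. Anal.} 46 (2014), 2185--2228.

\bibitem{MFV} B. Meerson, I. Fouxon and A. Vilenkin, Nonlinear theory of nonstationary low Mach number channel flows of freely cooling nearly elastic granular gases, \emph{Phys. Rev. E} 77 (2008), 021307.

\bibitem{PZ} R. Pan and W. Zhang, Compressible Navier--Stokes equations with temperature dependent heat conductivity, \emph{Commun. Math. Sci.} 13 (2015), 401--425.

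\bibitem{PAFM} A. Puglisi, M. Assaf, I. Fouxon and B. Meerson, Attempted density blowup in a freely cooling dilute granular gas: hydrodynamics versus molecular dynamics, \emph{Phys. Rev. E} 77 (2008), 021305.

\bibitem{Roz} O. Rozanova, Formation of singularities in solutions to ideal hydrodynamics of freely cooling inelastic gases, \emph{Nonlinearity} 25 (2012), 1547--1558.

\bibitem{Serre} D. Serre, Local existence for viscous system of conservation laws: $H^s$-data with $s>1+d/2$, \emph{Contemp. Math.} 526 (2010), 339--358.

\bibitem{Stam} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, \emph{Ann. Inst. Fourier} 15 (1965), 189--257.

\bibitem{SZZ} Y. Sun, J. Zhang and X. Zhao, Nonlinearly exponential stability for the compressible Navier--Stokes equations with temperature-dependent transport coefficients, \emph{J. Differential Equations} 286 (2021), 676--709.

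\bibitem{WZ} T. Wang and H. Zhao, One-dimensional compressible heat-conducting gas with temperature-dependent viscosity, \emph{Math. Models Methods Appl. Sci.} 26 (2016), 2237--2275.

\bibitem{Young} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936), 251--282.

\end{thebibliography}

\end{document}
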